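# Global small solutions of three-dimensional compressible MHD without resistivity, in the whole space and with a no-slip wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniform magnetic field is nonlinearly stable for the isentropic compressible viscous MHD equations with zero resistivity on $\mathbb R^3$. No symmetry, Diophantine or admissibility condition is imposed. The same proof treats the half-space with a no-slip wall perpendicular to the field. We also obtain optimal decay rates.

## 1. The problem and the result

Let $\Omega=\mathbb R^2\times I$ with $I=\mathbb R$ or $I=(0,\infty)$. Write $x=(x_h,y)$, $\partial_3=\partial_y$ and $e=(0,0,1)$. We study

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho v)=0,\\
&\rho(v_t+v\cdot\nabla v)+\nabla\big(p(\rho)+\tfrac12|B|^2\big)=\mathcal Lv+B\cdot\nabla B,\\
&B_t+v\cdot\nabla B+B\operatorname{div}v=B\cdot\nabla v,\qquad \operatorname{div}B=0,
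\end{aligned}\tag{1.1}
$$

with $v=0$ on the wall $\{y=0\}$ in the half-space. Here $\mathcal L=\mu\Delta+(\mu+\mu')\nabla\operatorname{div}$, with $\mu>0$ and $\nu:=2\mu+\mu'>0$. We assume that $p$ is real-analytic near $1$ and that $c^2:=p'(1)>0$. This includes all laws $p=\mathrm{const}\cdot\rho^\gamma$, $\gamma\ge1$. On $\mathbb R^3$, scaling and rotation reduce any rest state with constant positive density and constant nonzero field to $(1,0,e)$.

### Previous results

Global existence for small data on $\mathbb R^3$ is stated as an open problem by Wu and Zhai [14]. In September 2026, Qiao, Sun, Wu and Xu [9] write that whether the system "possesses global small solutions on $\mathbb R^3$, without any further structural assumption, is still unknown". An $H^2$ result was announced in the 2012 preprint [10]. The later papers nevertheless list the problem as open, and we do not use that preprint.

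The closest known results are these.

- **On $\mathbb R^2$:** Hu [4], Wu and Wu [13], and Zhu [16], who needs only smallness in $H^3$.
- **On $\mathbb T^3$:** Wu and Zhai [14] for Diophantine background fields, and Li, Li, Wu and Xu [7] for the field $e$ under a reflection symmetry.
- **In a slab of finite depth:** Tan and Wang [11].
- **For incompressible flow on $\mathbb R^3$:** Xu and Zhang [15], under an admissibility condition which requires the perturbation to integrate to zero along field lines. Abidi and Zhang [1] removed that condition.
- **For incompressible flow in a half-plane with no slip:** Jin, Kagei, Ren, Wang and Zhai [5].

The torus and slab results rely on Poincaré-type inequalities along the field. These fail in our domains.

### The new result

A *strong solution* is one for which, on every bounded time interval,

$$
(\rho-1,v,B-e)\in L^\infty_tH^1,\quad \rho,\rho^{-1},B\in L^\infty_{t,x},\quad v\in L^2_t(H^2\cap W^{1,\infty}),\quad v_t\in L^2_{t,x}.
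$$

**Theorem 1.** There are $\varepsilon_0,C>0$ with the following property. Suppose that $\operatorname{div}B_0=0$ and

$$\varepsilon:=\|(\rho_0-1,v_0,B_0-e)\|_{W^{9,1}(\Omega)}\le\varepsilon_0 .$$

In the half-space, suppose also that $v_0=0$ and $B_0\cdot e=1$ on the wall.

**(a)** System (1.1) has a unique global strong solution. On $\mathbb R^3$ it is classical, with $(\rho-1,v,B-e)\in C([0,\infty);H^7)$.

**(b)** For $t>0$,

$$
\|(\rho-1,v,B-e)\|_{H^1}\le \frac{C\varepsilon}{(1+t)^{1/4}},\quad
\|(\rho-1,B-e)\|_{L^\infty}\le \frac{C\varepsilon}{(1+t)^{1/2}},\quad
\|\nabla v\|_{L^\infty}\le \frac{C\varepsilon}{t}.
$$

The gradient of the flow map stays within $C\varepsilon$ of the identity.

**(c)** Let $Y_\infty$ be the integral of $B_0/\rho_0-e$ along the initial field lines, defined in (2.1). If $Y_\infty\not\equiv0$, there is $c_0>0$, depending on the data, such that

$$\|(\rho-1,B-e)(t)\|_{L^q}\ge c_0(1+t)^{-\frac12(1-\frac1q)},\qquad 2\le q\le\infty .$$

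Part (c) applies, for example, when $B_0=e$, $\rho_0\ge1$ and $\rho_0\not\equiv1$. So the first two rates in (b) are optimal. The wall condition on $B_0$ is necessary for (b), because $B\cdot e$ is constant in time on a no-slip wall.

### Method

We use the idea of Wang and Xie [12] for viscoelastic flow at a no-slip wall. They square the sum of the viscous term and the elastic or pressure term. The transport equation for the deformation tensor $F$ turns the cross term into a time derivative. The constraints $\rho\det F=1$ and $\operatorname{div}(\rho F^T)=0$ then supply the remaining normal derivatives. For the density, this cancellation goes back to Matsumura and Nishida [8].

We complete $B/\rho$ to a tensor $F$ satisfying both constraints, so that (1.1) becomes a degenerate viscoelastic system. We then run the Wang–Xie argument globally in time (Step 2 of Proposition 3). Labels adapted to the field come from [15, 1]; see also [4, 11]. The total pressure is used as an unknown in [14, 16, 7]. The use of $t\partial_t$ is related to Angenent's time-scaling argument [2].

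Three further points make the proof close.

1. The initial displacement $Y_0$ need not decay as $y\to\infty$. We let $Y-Y_0$ grow like $t^{1/4}$ in $L^2_y$, while $\partial_3Y$ decays like $t^{-1/4}$. Interpolation keeps $Y$ bounded.
2. The rate $1/t$ for $\nabla v$ is not integrable. We use critical norms, with a supremum over dyadic time intervals.
3. The wall creates a slowly decaying layer in the total pressure, which we subtract explicitly.

Throughout, statements about the wall are void when $I=\mathbb R$.

## 2. The deformation tensor

Put $y_*=\inf I$ and $\beta=B_0/\rho_0-e$.

**Lemma 2.** There is a diffeomorphism $X_0=x+Y_0$ of $\overline\Omega$, fixing the wall, such that

$$Y_0(x_h,y)=\int_{y_*}^y\beta(X_0(x_h,s))\,ds,\qquad (\rho_0\circ X_0)\det\nabla X_0=1 .$$

The functions $u_0=v_0\circ X_0$, $\theta_0=\det\nabla X_0-1$ and $w_0=\partial_3Y_0$ are $O(\varepsilon)$ in $W^{6,1}$.

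*Proof.* Let $k(y)=\sum_{|\alpha|\le6}\sup_{x_h}|\partial^\alpha\beta(x_h,y)|$. Since $W^{9,1}$ is an algebra, Sobolev embedding gives $\|k\|_{L^1\cap L^\infty}\lesssim\varepsilon$. Hence $\int_Ik(s+Y_3(x_h,s))\,ds\lesssim\varepsilon$ for every bounded $Y$ that vanishes on the wall and has $|\partial_3Y|\le\frac12$. On this convex set the integral equation is a contraction in the supremum norm.

Differentiating the equation gives $\|Y_0\|_{W^{6,\infty}}\lesssim\varepsilon$ inductively, since the highest derivative on the right carries a factor $O(\varepsilon)$. So $X_0$ is a diffeomorphism, and composition with it is bounded on $W^{6,1}$.

Since $\partial_3X_0=(B_0/\rho_0)\circ X_0$, Liouville's formula gives

$$\partial_3\big[(\rho_0\circ X_0)\det\nabla X_0\big]=\det\nabla X_0\;(\operatorname{div}B_0)\circ X_0=0.$$

As $y\to y_*$ we have $\nabla_hY_0\to0$. The bracket therefore has the same limit as $(B_0\cdot e)\circ X_0$, which is $1$. Finally, $w_0=\beta\circ X_0$ and $\theta_0=(\rho_0^{-1}-1)\circ X_0$. ∎

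Define

$$Y_\infty(x_h)=\int_I w_0(x_h,y)\,dy. \tag{2.1}$$

Let $X=x+Y$ solve $X_t=v(t,X)$ with $X(0)=X_0$. Set

$$
\begin{gathered}
u=Y_t,\quad w=\partial_3Y,\quad \theta=\det\nabla X-1,\quad A=\operatorname{cof}\nabla X,\\
z=(\theta,w),\quad b=w-\theta e,\quad \Pi=b_3-c^2\theta,\quad Z=Y-Y(0).
\end{gathered}\tag{2.2}
$$

By Lemma 2, the first and third lines of (1.1) are solved by

$$\rho\circ X=\frac1{1+\theta},\qquad B\circ X=\frac{e+w}{1+\theta}=e+\frac b{1+\theta}. \tag{2.3}$$

Thus $F=(\nabla X)\circ X^{-1}$ satisfies the two constraints of [12], and $B=\rho Fe$.

Up to a constant, the total pressure $p+\frac12|B|^2$ equals $\Pi+R(z)$, where $R$ is analytic and $R(z)=O(|z|^2)$. Let $S(N)=\mu(N+N^T)+\mu'(\operatorname{tr}N)\mathrm{Id}$, and define

$$V(\nabla Y)\nabla u=S\big(\nabla u(\nabla X)^{-1}\big)A-S(\nabla u).$$

Then $V$ is analytic and $V(0)=0$. We have Piola's identity $\partial_jA_{ij}=0$, and $A^T(B\circ X)=e$. The momentum equation therefore becomes

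$$
u_t-\mathcal Lu+\nabla\Pi-\partial_3b=f:=\operatorname{div}G,\qquad \theta=\operatorname{div}Y+Q, \tag{2.4}
$$

where

$$
\begin{aligned}
G&=V(\nabla Y)\nabla u-(A-\mathrm{Id})\Pi-R(z)A-\frac{\theta b}{1+\theta}\otimes e,\\
Q&=\det(\mathrm{Id}+\nabla Y)-1-\operatorname{div}Y .
\end{aligned}\tag{2.5}
$$

Piola's identity also gives

$$
\begin{aligned}
&h:=Q_t=(A-\mathrm{Id}):\nabla u=\operatorname{div}H, && H=(A-\mathrm{Id})^Tu,\\
&\partial_3^2Q=\operatorname{div}K, && K=\partial_3\big((A-\mathrm{Id})^Tw\big).
\end{aligned}\tag{2.6}
$$

On the wall $Y=0$, so $\nabla Y$ has rank at most one there. Hence $Q=0$ and $H=0$ on the wall.

## 3. The linear estimate

Take the Fourier transform in $x_h$ and fix a frequency $\xi\ne0$. In this section we omit hats. Thus $\nabla=(i\xi,\partial_3)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(I)$. Put

$$r=|\xi|,\quad\lambda=\min(1,r),\quad\Lambda=\max(1,r),\quad\tau=1+t,\quad\varphi=1+\lambda^2t .$$

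Note that $r=\lambda\Lambda$. Define the wall weight

$$m=1+\tau^{1/4}(1+y)^{-1/2}\ \text{ if }I=(0,\infty),\qquad m=1\ \text{ if }I=\mathbb R.$$

For a function $s(t)\ge0$, let

$$[s]^2=\sup_{T>0}\ \varphi(T)^{-1/2}\int_0^T\varphi s^2\,dt .$$

Consider the linear system

$$u_t-\mathcal Lu+\nabla\Pi-\partial_3b=f,\qquad \theta_t=\operatorname{div}u+h,\qquad w_t=\partial_3u, \tag{3.1}$$

with $u=0$ on the wall. Here $z,b,\Pi$ are as in (2.2), and $Z=\int_0^tu$.

Let $u_0\in H^1_0$, $z_0\in H^1$, $f\in L^2_{\rm loc}L^2$ and $h\in L^2_{\rm loc}H^1$. Then (3.1) has a unique global solution with $u\in H^1_{\rm loc}L^2\cap L^2_{\rm loc}H^2$ and $z\in H^1_{\rm loc}H^1$. This follows from $L^2$ maximal regularity for the self-adjoint operator $\mathcal L$, by contraction on time intervals of a fixed length.

**Proposition 3.** Suppose in addition that

$$f=\operatorname{div}G,\quad h=\operatorname{div}H,\quad \partial_3\operatorname{div}b=-\operatorname{div}K,\quad H_3=b_3=0\text{ on the wall}. \tag{3.2}$$

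Set $M=d+[\sigma]$, where

$$
\begin{aligned}
d&=\Lambda\|(u_0,z_0)\|+\|\partial_3(u_0,z_0)\|+\Lambda^2\|z_0\|_{L^1},\\
\sigma&=\|f\|+\Lambda\|G\|+\Lambda\|h\|+\|\partial_3h\|+\Lambda^2\|mH\|+\|K\|.
\end{aligned}
$$

Then, uniformly in $\xi$ and $t$,

$$\Lambda\|(u,z)\|+\|\partial_3(u,z)\|\lesssim\varphi^{-1/4}M,\qquad r^2\|Z\|\lesssim\varphi^{1/4}M. \tag{3.3}$$

Moreover $[s]\lesssim M$ for each of the following functions $s$:

$$
\Lambda\|\nabla u\|,\ \ \|\nabla^2u\|,\ \ \|u_t\|,\ \ \Big\|\frac{\nabla\Pi}m\Big\|,\ \ \Big\|\frac{\partial_3w}m\Big\|,\ \ \frac{\|\partial_3z\|}{\varphi^{1/4}},\ \ \frac{r^{1/2}\|z\|_\infty}{\varphi^{1/4}}. \tag{3.4}
$$

*Proof.* Fix $T$. Time integrals and suprema are over $[0,T]$. Let $\psi=\kappa+\lambda^2t$, where $\kappa\ge1$ is large and is fixed at the end. Until then, implicit constants do not depend on $\kappa$, and $\mathcal M$ denotes any quantity bounded by $C_\kappa\varphi(T)^{1/2}M^2$. We have

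$$
\kappa d^2+\int\psi\sigma^2\le\mathcal M,\qquad \lambda\int_0^t\sigma\lesssim\varphi(t)^{1/4}M,\qquad \lambda^2\int\varphi^{-1/2}\le2\varphi(T)^{1/2}. \tag{3.5}
$$

The middle bound follows from Cauchy–Schwarz on each interval $\{2^k\le\varphi<2^{k+1}\}$. We also use

$$r\alpha^{1/2}\|g\|_\infty^2\le r^2\|g\|^2+\alpha\|\partial_3g\|^2\qquad(\alpha>0). \tag{3.6}$$

On $H^1_0$, the form $\mathfrak a(g)=\mu\|\nabla g\|^2+(\mu+\mu')\|\operatorname{div}g\|^2$ is comparable to $\|\nabla g\|^2$.

**Step 0: the wall layer.** In the half-space let $\theta_*(t)=\theta(t,0)$ and

$$\Pi_2=-c^2\theta_*e^{-ry},\qquad \ell=-r^{-1}\nabla\Pi_2 .$$

In the whole space let $\theta_*,\Pi_2,\ell$ be zero. Put $\Pi_1=\Pi-\Pi_2$ and $\tilde w=w-\ell$. Since $b_3=0$ on the wall, $\Pi_1\in H_0^1$. Also

$$
\Delta\Pi_2=0,\quad \partial_3\ell=\nabla\Pi_2,\quad \ell_3=\Pi_2,\quad \|\ell\|_\infty\lesssim|\theta_*|,\quad r^2\|\ell\|^2=\|\nabla\Pi_2\|^2\lesssim r|\theta_*|^2. \tag{3.7}
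$$

Let $E=\|u\|^2+c^2\|\theta\|^2+\|b\|^2$ and $\mathcal E=E_0+E_1+E_2<\infty$, where

$$
\begin{aligned}
E_0&=r^2\Big(\sup\|\nabla Z\|^2+\int E\Big),\qquad
E_1=\Lambda^2\Big(\sup\psi E+\int\psi\|\nabla u\|^2\Big),\\
E_2&=\sup\psi\|(\nabla u,\partial_3\theta,\partial_3\tilde w)\|^2+\int\psi\|(u_t,\nabla^2u,\nabla\Pi_1,\partial_3\theta,\partial_3\tilde w)\|^2 .
\end{aligned}
$$

Apply (3.6) with $\alpha=\psi$, first to $\theta$ and then to $\tilde w$. With (3.7) this gives

$$\int r\psi^{1/2}\big(\|z\|_\infty^2+\|\ell\|_\infty^2\big)\lesssim\mathcal E. \tag{3.8}$$

In the half-space $m^{-2}\le\min(1,(1+y)\tau^{-1/2})$. Hence

$$\|\nabla\Pi_2/m\|^2\lesssim\min(r,\Lambda\tau^{-1/2})|\theta_*|^2\lesssim r\varphi^{-1/2}|\theta_*|^2,$$

and so

$$\int\varphi\big(\|\nabla\Pi/m\|^2+\|\partial_3w/m\|^2\big)\lesssim\mathcal E. \tag{3.9}$$

**Step 1: energy.** Pairing the momentum equation with $u$ gives

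$$\tfrac12E'+\mathfrak a(u)=\operatorname{Re}\big[(\nabla\Pi,H)-(G,\nabla u)\big].$$

Multiply by $\Lambda^2\psi$ and integrate. Since $\Lambda^2\psi'=r^2$, (3.5) and (3.9) yield

$$E_1\lesssim E_0+\mathcal M+(\mathcal M\mathcal E)^{1/2}. \tag{3.10}$$

**Step 2: second derivatives.** We show that

$$E_2\lesssim\mathcal R:=E_0+E_1+\mathcal M. \tag{3.11}$$

Call $g$ *controlled* if $\int\psi\|g\|^2\lesssim\mathcal R$. By (3.1), $\Lambda\nabla u$ and $\Lambda z_t$ are controlled. Pairing the momentum equation with $u_t$ gives

$$
\|u_t\|^2+\frac d{dt}\operatorname{Re}\Big[\tfrac12\mathfrak a(u)-(\Pi,\operatorname{div}u)+(b,\partial_3u)\Big]
=\operatorname{Re}\big[(f,u_t)-(\Pi_t,\operatorname{div}u)+(b_t,\partial_3u)\big].
$$

Multiply by $\psi$, integrate, and use $\psi'=\min(1,r^2)$. It follows that $u_t$ is controlled and that $\sup\psi\|\nabla u\|^2\lesssim\mathcal R$.

We now use the cancellation of [12]. If $(a_1\partial_t+a_2)g=k$ with constants $a_1,a_2>0$, then

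$$\|k\|^2=a_1^2\|g_t\|^2+a_2^2\|g\|^2+a_1a_2\frac d{dt}\|g\|^2 .$$

Since $\psi'\le\psi/\kappa$, for large $\kappa$ we get

$$\sup\psi\|g\|^2+\int\psi\|(g,g_t)\|^2\lesssim\kappa\|g(0)\|^2+\int\psi\|k\|^2. \tag{3.12}$$

The third component of the momentum equation reads

$$(\nu\partial_t+c^2)\partial_3\theta=\partial_tu_3-f_3+\nu\partial_3h+\mu(r^2u_3+i\xi\cdot\partial_3u_h).$$

The right side is controlled. So (3.12) gives the required bounds for $\partial_3\theta$ and controls $\partial_3\theta_t$. Hence $\nabla\operatorname{div}u=\nabla(\theta_t-h)$ is controlled. So is $\nabla\partial_t\Pi_2$, by (3.6) applied to $\theta_t$ with $\alpha=1$.

Taking the divergence of the momentum equation and using (3.2), we find

$$\Delta\Pi_1=\operatorname{div}(f-u_t+\nu\nabla\operatorname{div}u-K).$$

Testing with $\Pi_1\in H^1_0$ shows that $\nabla\Pi_1$ is controlled.

The horizontal components of the momentum equation read

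$$(\mu\partial_t+1)\partial_3\tilde w_h=\partial_tu_h-f_h+\mu r^2u_h+i\xi\big(\Pi_1-\mu\partial_t\Pi_2-(\mu+\mu')\operatorname{div}u\big).$$

The right side is controlled, and $\|\partial_3\tilde w(0)\|\lesssim d$. So (3.12) gives the required bounds for $\partial_3\tilde w_h$ and controls $\partial_t\partial_3\tilde w_h$. The identities

$$\partial_3^2u_h=\partial_t\partial_3\tilde w_h+i\xi\,\partial_t\Pi_2,\qquad \partial_3^2u_3=\partial_3\operatorname{div}u-i\xi\cdot\partial_3u_h$$

now control $\nabla^2u$.

Finally, $\tilde w_3=\Pi_1+(1+c^2)\theta$ and $\partial_t\partial_3\tilde w_3=\partial_3^2u_3-\partial_3\partial_t\Pi_2$. Thus $\partial_3\tilde w_3$ and its time derivative are controlled, and (3.12) bounds its supremum. This proves (3.11).

**Step 3: displacement.** Pair the momentum equation with $Z$. Use

$$\operatorname{div}Z=\theta-\theta_0-\operatorname{div}\int_0^tH,\qquad \partial_3Z=w-w_0,\qquad \nabla\Pi=\nabla\Pi_1+\partial_3\ell,\qquad \ell_3=\Pi_2 .$$

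The result is

$$
\begin{aligned}
&\frac d{dt}\Big[\operatorname{Re}(u,Z)+\tfrac12\mathfrak a(Z)\Big]+c^2\|\theta\|^2+\|b\|^2\\
&\quad=\|u\|^2+\operatorname{Re}\Big[(\ell,b)+c^2(\theta,\theta_0)+(b-\ell,b_0)-(G,\nabla Z)+\Big(\nabla\Pi_1,\int_0^tH\Big)\Big].
\end{aligned}
$$

Multiply by $r^2$ and integrate. Since $\psi\ge\kappa$, (3.7) and (3.8) give

$$r^2|(u,Z)|\le\kappa^{-1/2}\mathcal E,\qquad r^2\int\|u\|^2\le\kappa^{-1}\mathcal E,\qquad r^2\int|(\ell,b)|\lesssim\kappa^{-1/4}\mathcal E.$$

By (3.8), the terms containing $\theta_0$ and $b_0$ are bounded by a constant times

$$r^2\|z_0\|_{L^1}\int(\|z\|_\infty+\|\ell\|_\infty)\lesssim \lambda r^{-1/2}d\,\mathcal E^{1/2}\Big(\lambda^2\int\varphi^{-1/2}\Big)^{1/2}.$$

Here $\lambda r^{-1/2}\le1$. The term containing $G$ is at most $E_0^{1/2}\lambda\int\sigma$.

For the last term, (3.5) gives $r^2\|\int_0^tH\|\le\lambda^2\int_0^t\sigma\lesssim\lambda\varphi^{1/4}M$. Its contribution is therefore $\lesssim E_2^{1/2}M(\lambda^2\int\varphi^{-1/2})^{1/2}$. Using (3.5) once more, we obtain

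$$E_0\lesssim\kappa^{-1/4}\mathcal E+(\mathcal M\mathcal E)^{1/2}. \tag{3.13}$$

**Conclusion.** By (3.10), (3.11) and (3.13),

$$\mathcal E\lesssim\kappa^{-1/4}\mathcal E+\mathcal M+(\mathcal M\mathcal E)^{1/2}.$$

Fix $\kappa$ large. Then $\mathcal E\lesssim\varphi(T)^{1/2}M^2$.

Evaluate the suprema at $t=T$ and use $\|\partial_3\ell\|^2\lesssim r^2\|\theta\|^2+\|\partial_3\theta\|^2$. This gives (3.3). The bounds (3.4) follow from the definition of $\mathcal E$ and (3.7)–(3.9). ∎

## 4. The critical space

Let $D_j=\{t:2^j\le1+t<2^{j+1}\}$ for $j\ge0$. Put

$$\delta=\delta_j(\xi)=\lambda+2^{-j/2},\qquad \omega_k=\delta^{-1/2}\Lambda^{-k}.$$

Then $\delta\le2$, and $\varphi\approx2^j\delta^2$ on $D_j$. For $g(t,x)$, define the following functions of $(j,\xi)$:

$$|g|_{p,q;\alpha}=2^{j(\alpha-1/p)}\|\hat g(\cdot,\xi,\cdot)\|_{L^p(D_j;L^q(I))},\qquad |g|_N=|g|_{2,2;3/4}.$$

Thus $\alpha$ is a decay rate, measured in a time average. The Hölder and Minkowski inequalities give

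$$|g_1g_2|_{p,q;\alpha_1+\alpha_2}\lesssim|g_1|_{p_1,q_1;\alpha_1}*|g_2|_{p_2,q_2;\alpha_2}. \tag{4.1}$$

Here $1/p=1/p_1+1/p_2$, $1/q=1/q_1+1/q_2$, and $*$ is convolution in $\xi$.

We now regard $U=(Y,\theta)$ as a pair of independent unknowns, with $Y=0$ on the wall. The other quantities in (2.2), (2.5) and (2.6), and $f=\operatorname{div}G$, are defined from this pair. Set

$$
\begin{aligned}
|U|={}&\big|(\nabla u,\nabla^2u,\nabla\Pi/m,\partial_3w/m)\big|_N+|(z,\nabla z)|_{\infty,2;1/4}+|z|_{2,\infty;1/2}\\
&+|m\nabla Y|_{\infty,\infty;0}+|\nabla_h^2Z|_{\infty,2;-1/4}+|\nabla_h^2Y(0)|_{\infty,\infty;0}.
\end{aligned}
$$

With $\Gamma=t\partial_t$, define

$$\|U\|_{\mathcal X}=\sup_{j,\xi}\Big(\frac{|U|}{\omega_4}+\frac{|\Gamma U|}{\lambda^{-1}\omega_3}\Big).$$

The pairs whose horizontal Fourier transforms are functions, and for which this norm is finite, form a Banach space $\mathcal X$.

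**Lemma 4.**

(i) If $\hat U(\xi)$ satisfies the hypotheses of Proposition 3 and $Y(0)=\int_{y_*}^yw(0)$, then $|U|\lesssim\delta^{-1/2}M$.

(ii) If $|g|_N\le\delta^{-1/4}$ at $\xi$ for all $j$, then $[\|\hat g\|]\lesssim1$.

*Proof.* (i) A bound $[s]\lesssim M$ implies

$$2^{j/4}\|s\|_{L^2(D_j)}\lesssim2^{j/4}\varphi^{-1/4}M\approx\delta^{-1/2}M.$$

We also have $m\le2\tau^{1/4}$, $H^1(I)\subset L^\infty(I)$ and $\Lambda^2\|Y(0)\|_\infty\le d$. So (3.3) and (3.4) bound every term of $|U|$ except $|z|_{2,\infty;1/2}$ and $|m\nabla_hY|_{\infty,\infty;0}$.

By (3.4), $|z|_{2,\infty;1/2}\lesssim r^{-1/2}M$. This suffices if $2^j\lambda^2\ge1$. Otherwise $\varphi\approx1$ on $D_j$, and

$$\int_{D_j}\|z\|_\infty^2\lesssim\int_{D_j}\|z\|\|\partial_3z\|\lesssim2^{j/2}M^2\approx\delta^{-1}M^2.$$

For $\nabla_hY$, compare $Y(y)$ with its mean over $[y,y+l]$. This gives

$$\|Y\|_\infty\le\|Y(0)\|_\infty+l^{-1/2}\|Z\|+l^{1/2}\|w\|.$$

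Optimizing in $l$ and using (3.3), we get

$$r\|Y\|_\infty\le d+2\big(r^2\|Z\|\,\|w\|\big)^{1/2}\lesssim M.$$

In the half-space we also have $\tau^{1/4}y^{-1/2}r|Y|\le\tau^{1/4}r\|w\|\lesssim\delta^{-1/2}M$.

(ii) We have $\int_{D_j}\varphi\|\hat g\|^2\lesssim2^{j/2}\delta^{3/2}\lesssim2^{-j/4}+\lambda2^{j/2}$. Sum over $2^j\le1+T$. ∎

**Lemma 5.** For $k=3,4$, uniformly in $j$,

$$\omega_k*\omega_k\le\omega_k*(\lambda^{-1}\omega_k)\lesssim\delta^{-1/4}\Lambda^{-k}\lesssim\omega_k. \tag{4.2}$$

Moreover,

$$\int_{\Lambda(\eta)\ge\Lambda(\xi-\eta)}\omega_4(\eta)\,(\lambda^{-1}\omega_3)(\xi-\eta)\,d\eta\lesssim\delta^{-1/4}\Lambda^{-4}. \tag{4.3}$$

*Proof.* All the weights are at most $\lambda^{-3/2}\Lambda^{-3}$, which is integrable on $\mathbb R^2$.

Let $|\xi|>2$. The larger of $|\eta|$ and $|\xi-\eta|$ is at least $|\xi|/2>1$. Bound that factor pointwise and integrate the other. In (4.3), the larger frequency is $\eta$.

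Let $|\xi|\le2$. Bound the second factor by $\lambda^{-3/2}\Lambda^{-3}$. Using $\omega_k\le\lambda^{-1/2}$ for the first, the integral is $\lesssim\log(4/|\xi|)\lesssim\lambda^{-1/4}$. Using $\omega_k\le2^{j/8}\lambda^{-1/4}$ instead, it is $\lesssim2^{j/8}$. Finally, $\min(\lambda^{-1/4},2^{j/8})\approx\delta^{-1/4}$. ∎

**Proposition 6.** If $\|U\|_{\mathcal X}\le a$ with $a$ small, then

$$|(f,K,mh,m\nabla h,G,mH)|_N\lesssim a^2\delta^{-1/4}\Lambda^{-4}, \tag{4.4}$$

$$|(\Gamma f,\Gamma K,m\Gamma h,m\nabla\Gamma h)|_N\lesssim a^2\delta^{-1/4}\Lambda^{-3}. \tag{4.5}$$

For two such pairs $U_1,U_2$, the differences obey the same bounds with $a\|U_1-U_2\|_{\mathcal X}$ in place of $a^2$.

*Proof.* By Piola's identity, in schematic notation,

$$f=V\nabla^2u+V'\nabla^2Y\,\nabla u-(A-\mathrm{Id})\nabla\Pi-A\nabla R(z)-\partial_3\frac{\theta b}{1+\theta}.$$

Each entry of $\nabla^2Y$ is an entry of $\nabla w$ or of $\nabla_h^2Y$. Hence $f,K,h,\nabla h$ are finite sums of terms $\Phi(\nabla Y,\theta)\,\mathcal B$, where $\Phi$ is analytic near $0$ and $\mathcal B$ is one of the products

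$$\nabla Y\,\nabla u,\quad\nabla Y\,\nabla^2u,\quad\nabla w\,\nabla u,\quad\nabla_h^2Y\,\nabla u, \tag{4.6}$$

$$\nabla Y\,\nabla\Pi,\quad\nabla Y\,\partial_3w,\quad z\,\nabla z. \tag{4.7}$$

The products (4.7) occur only in $f$ and $K$. So we estimate (4.6) with the weight $m$ and (4.7) without it. We first take $\Phi=1$.

*All products except $\nabla_h^2Y\,\nabla u$.* Apply (4.1) as in the table. The last row uses $m\le2\tau^{1/4}$ and $H^1(I)\subset L^\infty(I)$.

| First factor | $(p,q;\alpha)$ | Second factor | $(p,q;\alpha)$ |
|---|---|---|---|
| $m\nabla Y$ | $(\infty,\infty;0)$ | $\nabla u,\ \nabla^2u,\ \nabla\Pi/m,\ \partial_3w/m$ | $(2,2;\frac34)$ |
| $z$ | $(2,\infty;\frac12)$ | $z,\ \nabla z$ | $(\infty,2;\frac14)$ |
| $m\nabla w$ | $(\infty,2;0)$ | $\nabla u$ | $(2,\infty;\frac34)$ |

Each product is $\lesssim|U|*|U|$ in $|\cdot|_N$. Since $\Gamma u=\partial_t\Gamma Y-u$, its $\Gamma$-derivative, with the same weight, is $\lesssim|U|*(|U|+|\Gamma U|)$. Now apply (4.2).

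*The product $\nabla_h^2Y\,\nabla u$.* Let $\eta$ and $\zeta$ be the frequencies of the two factors. Where $\Lambda(\eta)\le\Lambda(\zeta)$, use

$$|m\nabla_h^2Y|_{\infty,\infty;0}(\eta)\lesssim\Lambda(\zeta)|U|(\eta),\qquad \Lambda(\zeta)|\nabla u|_N(\zeta)\lesssim|U|(\zeta).$$

This part is again $\lesssim|U|*|U|$.

For the other part we claim that

$$|m\nabla u|_{2,\infty;1}+|m\nabla u|_N\lesssim|U|+|\Gamma U|\lesssim a\lambda^{-1}\omega_3. \tag{4.8}$$

For $j=0$ this holds because $m\lesssim1$. For $j\ge1$, the first term is bounded using $\nabla u=t^{-1}\nabla\Gamma Y$. For the second term, note that $m\lesssim1$ outside $0\le y\le2^{j/2}$. On that interval the $L^2$ norm is at most $2^{j/4}$ times the $L^\infty$ norm. This proves (4.8).

Now write $\nabla_h^2Y=\nabla_h^2Y(0)+\nabla_h^2Z$. Pair the two terms with $m\nabla u$, using respectively

$$(\infty,\infty;0)\times(2,2;\tfrac34),\qquad(\infty,2;-\tfrac14)\times(2,\infty;1).$$

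Then (4.3) gives the bound in (4.4).

For (4.5), use

$$\Gamma(\nabla_h^2Y\,\nabla u)=\nabla_h^2Y\,\Gamma\nabla u+\nabla_h^2u\,\nabla\Gamma Y .$$

We have $|m\nabla_h^2Y|_{\infty,\infty;0}+|\nabla_h^2u|_N\lesssim a\omega_3$. We also have $|\Gamma\nabla u|_N+|m\nabla\Gamma Y|_{\infty,\infty;0}\lesssim a\lambda^{-1}\omega_3$. So (4.2) applies with $k=3$.

*The terms $G$ and $mH$.* The only products not yet covered are $(m\nabla Y)(\Pi/m)$ and $(m\nabla Y)u$. Since

$$|(u,\Pi/m)|_N\lesssim r^{-1}|U|\le a\lambda^{-1}\omega_4,$$

(4.2) applies with $k=4$.

*Analytic coefficients.* The vector $g=(\nabla Y,\theta)$ satisfies $|g|_{\infty,\infty;0}\lesssim a\omega_4$ and $|\Gamma g|_{\infty,\infty;0}\lesssim a\lambda^{-1}\omega_3$. Expand $\Phi$ in its power series. By (4.1) and (4.2), each further factor multiplies the bound by at most $Ca$. In (4.5), $\Gamma$ falls on only one factor at a time, so (4.2) still applies. A monomial of degree $n$ thus costs at most $(n+1)(Ca)^n$, and the series converges for small $a$.

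All these estimates are multilinear. They hold when the factors come from different pairs, so telescoping gives the difference bounds. ∎

## 5. Proof of Theorem 1

### The fixed point

Lemma 2 and $W^{1,1}(I)\subset L^2(I)$ give $d(\xi)\lesssim\varepsilon\Lambda^{-4}$. Let $a=C_1\varepsilon$ with $C_1$ large, and consider the closed set

$$\mathcal K=\{U\in\mathcal X:\ \|U\|_{\mathcal X}\le a,\ Y(0)=Y_0\}.$$

*The set $\mathcal K$ is not empty.* Let $W=e^{\tau\partial_3^2}Y_0$, using the odd extension in the half-space. Take

$$Y=e^{-t}Y_0+(1-e^{-t})W,\qquad \theta=\frac{\partial_3Y_3}{1+c^2},$$

so that $\Pi=0$. At each frequency, for $k\ge1$ and $q\in\{2,\infty\}$, the heat kernel gives

$$\|W\|_\infty+\tau^{-1/4}\|W-Y_0\|+\tau^{\frac k2-\frac1{2q}}\|\partial_3^kW\|_{L^q}\lesssim_k\|w_0\|_{L^1}.$$

We also have $W_t=\partial_3^2W$, and $|Y|\le y^{1/2}\|\partial_3Y\|$ in the half-space. Term by term, these bounds give $|U|+|\Gamma U|\lesssim d$. So $U\in\mathcal K$ if $C_1$ is large.

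*The map.* Given $\bar U\in\mathcal K$, compute $f,G,Q,h,H,K$ from $\bar U$. Solve (3.1) at each frequency with the data $(u_0,\theta_0,w_0)$. Put $Y=Y_0+Z$ and $\mathcal T\bar U=U=(Y,\theta)$.

Since $\bar Y(0)=Y_0$, integration in time gives $w=\partial_3Y$ and $\theta=\operatorname{div}Y+Q$. Therefore

$$\operatorname{div}b=-\partial_3Q,\qquad b_3=-\operatorname{div}_hY_h-Q .$$

By (2.6), the hypotheses (3.2) hold.

At any frequency we may replace $G$ and $H$ in (3.2) by

$$G^\flat=-ir^{-2}f\otimes(\xi,0),\qquad H^\flat=-ir^{-2}h\,(\xi,0).$$

With this choice,

$$\sigma\lesssim\lambda^{-1}\|(f,K,mh,m\nabla h)\|. \tag{5.1}$$

Use $G,H$ for $r\le1$ and $G^\flat,H^\flat$ for $r>1$. Then (4.4) and Lemma 4 give

$$M\lesssim(\varepsilon+a^2)\Lambda^{-4},\qquad |U|\lesssim(\varepsilon+a^2)\omega_4. \tag{5.2}$$

*The estimate for $\Gamma U$.* The pair $\Gamma U$ has velocity $u+\Gamma u$. It solves (3.1) with data $(u_0,0,0)$ and sources

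$$f'=\Gamma f+2u_t-\mathcal Lu,\qquad h'=h+\Gamma h .$$

To justify this, let $(u',z')$ be the solution with these data and sources. The pairs $(\int_0^tu',\int_0^tz')$ and $(tu,\,tz-\int_0^tz)$ both solve (3.1) with zero data and sources $(u_0+\int_0^tf',\,th)$. They coincide by uniqueness.

Applying $\Gamma$ to the constraints on $b$ shows that (3.2) holds with $K'=\Gamma K$ and the $\flat$ choices for $f',h'$. By (3.4), $[\|2u_t-\mathcal Lu\|]\lesssim M$. Hence (5.1), Proposition 6 and Lemma 4 give

$$|\Gamma U|\lesssim(\varepsilon+a^2)\lambda^{-1}\omega_3.$$

We have shown that $\|\mathcal T\bar U\|_{\mathcal X}\le C(\varepsilon+a^2)$. The same argument with zero data gives

$$\|\mathcal T\bar U_1-\mathcal T\bar U_2\|_{\mathcal X}\le Ca\|\bar U_1-\bar U_2\|_{\mathcal X}.$$

For $C_1$ large and $\varepsilon_0$ small, $\mathcal T$ is a contraction of $\mathcal K$. Its fixed point solves (2.4). In particular $1+\theta=\det\nabla X$.

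### Existence and decay

The weights $\omega_4$ and $\lambda^{-1}\omega_3$ are integrable in $\xi$, uniformly in $j$. Hence

$$\|\nabla Y\|_{L^\infty(\Omega)}+t\|\nabla u\|_{L^\infty(\Omega)}\lesssim\varepsilon.$$

So $X(t)$ is a bi-Lipschitz map of $\Omega$ onto itself. The flow map $X(t)\circ X_0^{-1}$ has gradient $\mathrm{Id}+O(\varepsilon)$.

By (3.3), (5.2), Plancherel's theorem and $\varphi\ge\lambda^2\tau$,

$$\|(u,z)\|_{H^1(\Omega)}^2\lesssim\varepsilon^2\tau^{-1/2}\int_{\mathbb R^2}\lambda^{-1}\Lambda^{-8}\,d\xi\lesssim\varepsilon^2\tau^{-1/2}.$$

For $j\ge1$, the fundamental theorem of calculus in $t$ gives

$$|z|_{\infty,\infty;1/2}\lesssim|z|_{2,\infty;1/2}+|\Gamma z|_{2,\infty;1/2}.$$

For $j=0$ the left side is $\lesssim|U|$. Integrating in $\xi$, we get $\|z\|_{L^\infty(\Omega)}\lesssim\varepsilon\tau^{-1/2}$.

On bounded time intervals, (3.4) and (5.2) give $u_t,\nabla^2u\in L^2_{t,x}$ and $u\in L^2_tW^{1,\infty}$. The proof of Proposition 6 gives $\nabla^2Y\,\nabla u\in L^2_{t,x}$. By the chain rule, $v=u\circ X^{-1}$ and (2.3) define a global strong solution satisfying (b).

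### Uniqueness

Any strong solution with the same data has a Lipschitz flow. It therefore yields a solution $Y^\sharp$ of (2.4) with $Y^\sharp(0)=Y_0$ and with $\nabla Y^\sharp$ continuous in time in $L^\infty$. The equation has the form

$$u_t-\mathcal Lu=\operatorname{div}\big(V(\nabla Y)\nabla u+\Psi(\nabla Y)\big)$$

with $\Psi$ smooth. As long as $\nabla Y^\sharp$ is small, the difference $g=u-u^\sharp$ satisfies, for some $c_1>0$,

$$\frac d{dt}\|g\|_{L^2}^2+c_1\|\nabla g\|_{L^2}^2\lesssim\big(1+\|\nabla u\|_{L^\infty}^2\big)\,t\int_0^t\|\nabla g\|_{L^2}^2 .$$

Gronwall's inequality gives $g=0$ on that interval. By continuity, $Y^\sharp=Y$ for all time.

### Regularity on $\mathbb R^3$

The data lie in $H^7$. We use the standard local theory [6]: for such data there is a solution with $(\rho-1,v,B-e)\in C_tH^7$ and $v\in L^2_tH^8$. It continues as long as its $H^7$ norm stays bounded and $\rho$ stays close to $1$. By uniqueness, it is our solution.

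Let $\mathcal H=\|(\rho-1,v,B-e)\|_{H^7}$. Write the momentum equation as $v_t-\mathcal Lv=\mathcal F$. Recall the Moser inequality

$$\|\partial^\alpha g_1\,\partial^{\alpha'}g_2\|_{L^2}\lesssim\|g_1\|_{L^\infty}\|g_2\|_{H^7}+\|g_2\|_{L^\infty}\|g_1\|_{H^7},\qquad|\alpha|+|\alpha'|\le7 .$$

Together with $\|(\rho-1,B-e)\|_{L^\infty}\lesssim\varepsilon$, it gives

$$
\begin{aligned}
\|\mathcal F\|_{H^6}&\lesssim\varepsilon\|\nabla v\|_{H^7}+(1+\|v\|_{W^{1,\infty}})\mathcal H,\\
\frac d{dt}\|(\rho-1,B-e)\|_{H^7}^2&\lesssim\|\nabla v\|_{L^\infty}\mathcal H^2+\|\nabla v\|_{H^7}\mathcal H .
\end{aligned}
$$

The viscous dissipation absorbs the terms containing $\|\nabla v\|_{H^7}$. Thus $(\mathcal H^2)'\lesssim(1+\|v\|_{W^{1,\infty}}^2)\mathcal H^2$. The coefficient is integrable on bounded intervals, so the $H^7$ solution is global. This completes (a).

### Optimality

Suppose that $Y_\infty\not\equiv0$. Since $Y_\infty\in L^1(\mathbb R^2)$, there is a real Schwartz vector field $\chi(x_h)$ with $\int Y_\infty\cdot\chi=1$ and with $\hat\chi$ compactly supported away from $0$. Choose $g\in C_c^\infty(\mathbb R)$ with $g(0)=1$. Since $w=w_0+\partial_3Z$ and $Z=0$ on the wall,

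$$\int_\Omega w\cdot\chi\,g(y/l)\,dx=\int_\Omega w_0\cdot\chi\,g(y/l)\,dx-\frac1l\int_\Omega Z\cdot\chi\,g'(y/l)\,dx .$$

The first term on the right tends to $1$ as $l\to\infty$. By (3.3), the second is $O(\tau^{1/4}l^{-1/2})$.

Take $l=l_0\tau^{1/2}$ with $l_0$ large. Then the left side is at least $\frac12$ for all $t$, and Hölder's inequality gives

$$\|w\|_{L^q}\gtrsim\tau^{-\frac12(1-\frac1q)}.$$

Since $w=(B/\rho-e)\circ X$ and $\det\nabla X\approx1$, this proves (c). ∎
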